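\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\inner}[2]{\langle #1,#2\rangle}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\Gap}{\operatorname{Gap}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{algorithm}{Algorithm}

\title{An $\widetilde O(\sqrt m+\varepsilon^{-2/7})$ homotopy proximal-Newton algorithm for smooth convex programs and monotone variational inequalities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a convex program with $m$ inequality constraints, whose objective and constraint functions have Lipschitz continuous Hessians, can be solved to accuracy $\varepsilon$ by solving $\widetilde O(\sqrt m+\varepsilon^{-2/7})$ linear systems. No self-concordance of the data is assumed. Up to logarithmic factors, this is the sum of the interior-point bound for linear programming and the optimal bound for unconstrained second-order minimization. The same bound holds for variational inequalities in which an affine monotone map is added to the gradient. A nonlinear monotone map with Lipschitz continuous derivative adds a term of order $\varepsilon^{-2/5}$. Both exponents of $\varepsilon$ are optimal.
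\end{abstract}

\section{Introduction}\label{sec:intr}

Consider the variational inequality problem (VIP)
\begin{equation}\label{eq:vip}
\text{find } x\in C \text{ such that } \inner{F(x)}{z-x}\ge 0\quad\forall z\in C,
\end{equation}
where
\[
F=\nabla f+M,\qquad C=\{x\in\R^n\mid g_i(x)\le0,\ i=1,\dots,m\}.
\]
The functions $f,g_1,\dots,g_m$ are convex with Lipschitz continuous Hessians, and $M$ is monotone with a Lipschitz continuous derivative (see Section~\ref{sec:main}). The case $M=0$ is smooth convex programming, and the case $f=0$ is the general smooth monotone VIP.

A proximal-Newton method for \eqref{eq:vip} solves, at each iteration, a linearized problem over $C$. Alves, Pereira and Svaiter \cite{APS} used a homotopy to obtain an $O(\varepsilon^{-2/3})$ method that needs only one such subproblem per iteration. For sets $C$ as above, they suggest passing to the Lagrangian and running an interior-point method on each subproblem. The bound on the total work is then a product of an outer and an inner iteration count. The same happens with the faster outer methods now available.

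We ask for the total number of \emph{linear systems} needed to solve \eqref{eq:vip}. There are two classical benchmarks. Linear programs can be solved with $O(\sqrt m\log(1/\varepsilon))$ systems \cite{Ren,NN}. Unconstrained convex minimization has second-order complexity $\Theta(\varepsilon^{-2/7})$ \cite{MS13,Carmon,KG,ASS}. We prove that, up to logarithms, the sum of these two quantities suffices for general smooth convex programs.

\medskip\noindent{\bf Main contributions.}
Let $D$ bound the distance from the starting point to a solution. Let $L$ be a Lipschitz constant for the Hessian of the Lagrangian, evaluated at given bounds on the multipliers (see \eqref{eq:L}), and let $L_M$ be a Lipschitz constant for $M'$.
\begin{itemize}
\item[(i)] Algorithm~\ref{alg:main} finds an $\varepsilon$-solution of \eqref{eq:vip} after solving
\begin{equation}\label{eq:bound}
O\left(\sqrt m\,\Lambda+\Big(\frac{LD^3}{\varepsilon}\Big)^{2/7}\Lambda^{9/7}+\Big(\frac{L_MD^3}{\varepsilon}\Big)^{2/5}\Lambda^{7/5}\right)
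\end{equation}
linear systems of order $n$, where $\Lambda$ is the logarithm in \eqref{eq:Lambda} and $m$ is replaced by $1$ if $m=0$. See Theorem~\ref{th:main02}. The starting point may be infeasible, and no bound on the Hessians is needed.
\item[(ii)] For convex programs the bound is $\widetilde O(\sqrt m+\varepsilon^{-2/7})$ (Corollary~\ref{cor:cp}). The curvature of the constraints, and not only that of the objective, enters with the exponent $2/7$. For linear and convex quadratic data we recover $O(\sqrt m\,\Lambda)$.
\item[(iii)] An affine monotone $M$ costs nothing. In particular, saddle-point problems with bilinear coupling are solved with the exponent $2/7$, although $2/5$ is optimal for general smooth monotone VIPs.
\end{itemize}

\noindent{\bf Some related works.}
The polynomial theory of interior-point methods \cite{NN} requires a self-concordant barrier, and the logarithmic barrier of the $g_i$ need not be one. Barrier methods under Lipschitz assumptions were analyzed by Hinder and Ye \cite{HY}. For convex programs, Hamad and Hinder \cite{HH} recently proved an $O(\varepsilon^{-2/3})$ iteration bound. Monteiro, Sicre and Svaiter \cite{MSS} and Sicre and Svaiter \cite{SS} combined the Newton proximal extragradient method of \cite{MS12} with interior-point steps for monotone problems, also with the exponent $2/3$. These works are the closest to ours in that their iterations reduce to linear systems.

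Better exponents are known when constrained subproblems are regarded as free. For minimization, the exponent $2/7$ is due to Monteiro and Svaiter \cite{MS13}; see also \cite{Carmon,KG}. High-order methods that keep Taylor models of functional constraints in the subproblem appear in \cite{DN}. For saddle-point problems, the exponent $2/3$ was lowered to $4/7$ in \cite{CLLZ}. The optimal exponent $2/5$ for monotone VIPs was obtained in \cite{ZW,ZC,JY}. Applying these last methods to the Lagrangian system, with an interior-point method for the subproblems, leads to bounds of the form $\sqrt m\,\varepsilon^{-2/5}$. Treating $\nabla f$ and $M$ at different rates is the idea of Chen, Lan and Ouyang \cite{CLO} for first-order methods.

\medskip\noindent{\bf Our approach.}
As in \cite{APS}, we follow a homotopy instead of searching for a proximal parameter. Accelerated methods average their gradients over a long horizon, of length $K$ say. If the gradient of a barrier is averaged in this way, then the multipliers may jump between iterations, and every subproblem may require many Newton steps. If it is not averaged, then the barrier acts as a friction, in the spirit of Hessian-driven damping \cite{AABR}. The multipliers then move slowly as soon as $K\ge\sqrt m$. However, the curvature of the constraints is no longer averaged either, and the exponent $2/7$ is lost.

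We resolve this conflict by separating the direction of a constraint from its multiplier. Each constraint carries an aggregate affine minorant, as in bundle methods \cite{Kiw}. The multiplier of this minorant is not averaged. The nonlinear function itself, smoothed as in \cite{Nes05}, enters each subproblem only with weight $O(1/K)$. A shift records the displacement of the minorant and is released slowly. The dissipation of one Lyapunov function then pays for all Newton steps, accepted or rejected. Using such a dissipation to bound the error of an extrapolated point is an idea found in \cite{MS13,ZW,ZC,JY}.

\medskip\noindent{\bf General notation.}
The norm $\norm\cdot$ is Euclidean, $\norm u_H^2=\inner{Hu}{u}$ and $[t]_+=\max\{t,0\}$. All constants in $O(\cdot)$ are absolute. We put
\[
\psi(y)=-\log\big(4y(1-y)\big)\ge0\quad(0<y<1),\qquad \chi(c)=\max_{0<y<1}\,\{cy-\psi(y)\}.
\]
The maximum is attained at $y=\frac12+c/(4+2\sqrt{4+c^2})$. For $y\in(0,1)^J$ let $\Psi(y)=\sum_j\psi(y_j)$ and $\norm v_y=\norm v_{\nabla^2\Psi(y)}$, and let $\norm\cdot_y^*$ be the dual norm. The facts we need about these objects are collected in Lemma~\ref{lm:aux}. Throughout,
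\[
\omega_0=10^{-4},\qquad \delta=6\omega_0^2 .
\]

\section{On a Newton homotopy method for primal-dual systems}\label{sec:basic}

This section analyzes the solver that Algorithm~\ref{alg:main} calls at each iteration. Its data are vectors $b\in\R^n$ and $d\in\R^J$, and maps $P:\R^n\to\R^n$ and $c=(c_1,\dots,c_J):\R^n\to\R^J$ such that
\begin{equation}\label{eq:data}
\begin{aligned}
&P-I\text{ is monotone and }P'\text{ is $1$-Lipschitz},\\
&c_j\text{ is convex, }\nabla^2c_j\text{ is $l_j$-Lipschitz, and }\textstyle\sum_jl_j\le1 .
\end{aligned}
\end{equation}
For $h\in[0,1]$ consider the system
\begin{equation}\label{eq:sys}
P(x)+\sum_jy_j\nabla c_j(x)=(1-h)b,\qquad c(x)-\nabla\Psi(y)=(1-h)d,\qquad y\in(0,1)^J .
\end{equation}
It has a solution for each $h$. Indeed, eliminating $y$ leaves an equation for the continuous, strongly monotone map $P+\nabla\sum_j\chi(c_j(\cdot)-(1-h)d_j)$.

\begin{definition}\label{def:app}
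Let $\pi=(x,y,t)$, where $y\in(0,1)^J$ and each $t_j$ is an affine function with $t_j\le c_j$. Put
\[
r(\pi)=P(x)+\sum_jy_j\nabla t_j-(1-h)b,\qquad \Phi_\pi=\sum_jy_j(c_j-t_j).
\]
We call $\pi$ an \emph{$s$-approximate solution at $h$} if
\[
\norm{r(\pi)}\le s,\qquad \norm{c(x)-\nabla\Psi(y)-(1-h)d}_y^*\le s,\qquad \Phi_\pi(x)\le s^2 .
\]
\end{definition}

The function $\Phi_\pi$ is convex and nonnegative, and its Hessian is $1$-Lipschitz.

\begin{algorithm}[Newton homotopy for \eqref{eq:sys}]\label{alg:hom}\ \\
{\bf Input:} a $3\delta$-approximate solution $\pi$ at $h=0$, and a vector $q\in\R^n$.\\
Process the interval $[0,1]$ and return $\pi$. To process $[h,h']$, with $\alpha=h'-h$ and current triple $\pi=(x,y,t)$, perform the following \emph{trial}.
\begin{enumerate}
\item Set $\tilde x=x+\alpha q$ and $\hat x=\tilde x-\big(I+\nabla^2\Phi_\pi(\tilde x)\big)^{-1}\nabla\Phi_\pi(\tilde x)$.
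\item With $S=\nabla^2\Phi_\pi(\hat x)$, solve for $(u,v)$ the linear system
\begin{equation}\label{eq:newton}
\begin{aligned}
(P'(\hat x)+S)u+c'(\hat x)^Tv&=(1-h')b-P(\hat x)-c'(\hat x)^Ty,\\
-c'(\hat x)u+\nabla^2\Psi(y)v&=c(\hat x)-\nabla\Psi(y)-(1-h')d .
\end{aligned}
\end{equation}
\item Let $\omega(u,v)=(\norm u_{I+S}^2+\norm v_y^2)^{1/2}$. If $\omega(u,v)\le\omega_0$, \emph{accept}: replace $\pi$ by $(\hat x+u,\,y+v,\,t')$, where $t_j'$ is the tangent of $c_j$ at $\hat x+\frac{y_j}{y_j+v_j}u$. Otherwise \emph{reject}, and process the left and then the right half of $[h,h']$.
\end{enumerate}
\end{algorithm}

Two remarks are in order.
\begin{itemize}
\item[(i)] The vector $q$ is a guess for the total displacement of $x$. The cost of the algorithm will depend on the error of this guess, and not on the displacement itself.
\item[(ii)] Denote by $\mathcal K(u,v)$ the left-hand side of \eqref{eq:newton}. Then $\inner{\mathcal K(u,v)}{(u,v)}\ge\omega(u,v)^2$. So $\mathcal K$ is invertible, and its inverse has norm at most $1$ from the dual of the norm $\omega$ to the norm $\omega$.
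\end{itemize}

For any $(u,v)$ with $\omega=\omega(u,v)\le1/2$, Lemma~\ref{lm:aux}(a),(d) gives $|v_j|\le\omega y_j$ and
\begin{equation}\label{eq:rem}
\begin{aligned}
&\norm{c(\hat x+u)-c(\hat x)-c'(\hat x)u}_y^*+\norm{\nabla\Psi(y+v)-\nabla\Psi(y)-\nabla^2\Psi(y)v}_y^*\\
&\qquad\le\tfrac12\norm u_S^2+\tfrac16\norm u^3+2\omega^2\le3\omega^2 .
\end{aligned}
\end{equation}

\begin{lemma}\label{lm:acc}
An accepted trial produces a $\delta$-approximate solution at $h'$.
\end{lemma}

\begin{proof}
Let $\omega=\omega(u,v)\le\omega_0$, $y'=y+v$ and $\vartheta_j=y_j/y_j'$. Then $\vartheta_j\le2$ and $|1-\vartheta_j|\le2\omega$. The vector $y_j'\nabla t_j'=y_j'\nabla c_j(\hat x+\vartheta_ju)$ differs from $y_j'\nabla c_j(\hat x)+y_j\nabla^2c_j(\hat x)u$ by at most $l_j\omega^2$. The linearization error of $P$ is at most $\omega^2/2$. Hence the first residual is at most $\frac32\omega^2$. By \eqref{eq:rem} and Lemma~\ref{lm:aux}(a), the second is at most $6\omega^2$. Finally,
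\[
\sum_jy_j'(c_j-t_j')(\hat x+u)\le\sum_j\frac{y_j'}2(1-\vartheta_j)^2\big(\norm u^2_{\nabla^2c_j(\hat x)}+2l_j\norm u^3\big)\le6\omega^4\le\delta^2.\qedhere
\]
\end{proof}

Let $\pi$ and $\pi'$ be $3\delta$-approximate solutions at $h$ and $h'=h+\alpha$, with $\alpha>0$. Write $\Delta$ for the difference between primed and unprimed quantities. For $\mathcal J\subset\{1,\dots,J\}$ let
\[
e_{\mathcal J}=\sum_{j\in\mathcal J}\big(\inner{\Delta(y_j\nabla t_j)}{\Delta x}+\alpha d_j\Delta y_j\big),
\]
and define the \emph{dissipation}
\begin{equation}\label{eq:e}
e(\pi,\pi')=\inner{\Delta P-\Delta x}{\Delta x}+e_{\{1,\dots,J\}}+\norm{\Delta x-\alpha q}^2+54\delta^2 .
\end{equation}

\begin{lemma}\label{lm:diss}
We have $e_{\mathcal J}\ge-54\delta^2$ for every $\mathcal J$. With $B=\inner{\nabla\Psi(y')-\nabla\Psi(y)}{\Delta y}\ge0$,
\[
e(\pi,\pi')\ge\norm{\Delta x-\alpha q}^2+\Phi_\pi(x')+B/2 .
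\]
\end{lemma}

\begin{proof}
Writing $t_j=c_j-(c_j-t_j)$, and likewise for $t_j'$, we obtain
\[
e_{\{1,\dots,J\}}=\inner{c(x')-c(x)+\alpha d}{\Delta y}+\Phi_\pi(x')+\Phi_{\pi'}(x)-\Phi_\pi(x)-\Phi_{\pi'}(x').
\]
By Definition~\ref{def:app} and Lemma~\ref{lm:aux}(b), the first term is at least
\[
B-3\delta\big(\norm{\Delta y}_y+\norm{\Delta y}_{y'}\big)\ge B-6\delta(B+\sqrt B)\ge B/2-36\delta^2 .
\]
Thus $e_{\{1,\dots,J\}}\ge\Phi_\pi(x')+B/2-54\delta^2$. The same computation applies to any subset of the indices. It remains to use the monotonicity of $P-I$.
\end{proof}

\begin{lemma}\label{lm:rej}
Let the current triple $\pi$ be a $3\delta$-approximate solution at $h$. If some $3\delta$-approximate solution $\pi'$ at $h'$ satisfies $e(\pi,\pi')\le(\omega_0/8)^2$, then the trial for $[h,h']$ is accepted.
\end{lemma}

\begin{proof}
Let $s=\omega_0/8$. By Lemma~\ref{lm:diss}, $\norm{x'-\tilde x}^2+\Phi_\pi(x')+B/2\le s^2$.

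Let $Q$ be the second-order Taylor polynomial at $\tilde x$ of $\Phi_\pi+\frac12\norm{\cdot-\tilde x}^2$. It is convex, its Hessian is $H=I+\nabla^2\Phi_\pi(\tilde x)$, and its minimizer is $\hat x$. We have $Q(x')\le2s^2$. Since $\Phi_\pi\ge0$, we also have $Q(z)\ge\frac13\norm{z-\tilde x}^2$ whenever $\norm{z-\tilde x}\le1$. By convexity, $\hat x$ lies in this unit ball, and therefore $Q(\hat x)\ge0$. It follows that $\norm{x'-\hat x}_H^2\le4s^2$ and $I+S\preceq2H$.

Put $\bar u=x'-\hat x$ and $\bar v=y'-y$. Lemma~\ref{lm:aux}(b) gives $\norm{\bar v}_y\le2s$. Hence
\[
\bar\omega:=\omega(\bar u,\bar v)\le4s=\omega_0/2 .
\]

We now insert $(\bar u,\bar v)$ in \eqref{eq:newton}. By \eqref{eq:rem}, the residual of the second equation has $\norm\cdot_y^*$-norm at most $6\delta+3\bar\omega^2$. Up to Taylor remainders of total norm at most $\bar\omega^2$, the residual of the first equation is
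\[
r(\pi')+\nabla\Phi_{\pi'}(x')-\sum_j\bar v_j\nabla^2c_j(\hat x)\bar u .
\]
Pair this vector with any $\xi$ such that $\norm\xi_{I+S}=1$. The first term contributes at most $3\delta$. The third contributes at most $\bar\omega^2$, because $|\bar v_j|\le\bar\omega y_j$. For the second, note that $\nabla^2\Phi_{\pi'}(x')\preceq2(I+S)$, so that
\[
0\le\Phi_{\pi'}(x'-\delta\xi)\le9\delta^2-\delta\inner{\nabla\Phi_{\pi'}(x')}{\xi}+\delta^2+\delta^3/6 .
\]
It therefore contributes at most $11\delta$. By remark (ii) above, the solution of \eqref{eq:newton} satisfies $\omega(u,v)\le\bar\omega+20\delta+5\bar\omega^2\le\omega_0$.
\end{proof}

\begin{theorem}\label{th:hom}
Algorithm~\ref{alg:hom} terminates and returns a $\delta$-approximate solution $\pi_1$ at $h=1$. If $\pi_0$ is its input, it performs $O(1+e(\pi_0,\pi_1))$ trials.
\end{theorem}

\begin{proof}
For an approximate solution $\pi$ at $h$, put
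\[
U=-\inner{b+2q}{x}+h\norm q^2+\inner dy+\inner{r(\pi)}{q}.
\]
Since $\Delta P+\sum_j\Delta(y_j\nabla t_j)=\Delta r-\alpha b$, expanding \eqref{eq:e} gives
\[
e(\pi,\pi')=\alpha\Delta U+\inner{\Delta r}{\Delta x-\alpha q}+54\delta^2 .
\]
Write $e=e(\pi,\pi')$. By Lemma~\ref{lm:diss}, the middle term is at most $6\delta\sqrt e\le e/2+18\delta^2$ in absolute value. Hence
\begin{equation}\label{eq:U}
e/2-72\delta^2\le\alpha\Delta U\le3e/2 .
\end{equation}

We have $\norm{\Delta x}\le\sqrt e+\norm q$, so $\Delta U\le C'(1+\sqrt e)$ for some $C'$ depending only on $b,d,q$. Take for $\pi'$ the exact solution at $h'$, with its tangents. Then \eqref{eq:U} and Lemma~\ref{lm:rej} show that all trials with $\alpha$ below a fixed threshold are accepted. So the algorithm terminates, and Lemma~\ref{lm:acc} describes its output.

Each processed interval now has a computed triple at both endpoints. By \eqref{eq:U}, $\alpha\Delta U\ge-72\delta^2$ on all these intervals. On a rejected interval, Lemma~\ref{lm:rej} and \eqref{eq:U} give $\alpha\Delta U\ge\omega_0^2/200$. Let $n_j$ and $a_j$ be the numbers of rejected and of accepted intervals of length $2^{-j}$. The rejected intervals of length $2^{-j}$, together with the accepted intervals of length at least $2^{-j}$, partition $[0,1]$. Summing $\Delta U$ over this partition yields
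\[
2^jn_j\frac{\omega_0^2}{200}-72\delta^2\sum_{i\le j}2^ia_i\le\frac32\,e(\pi_0,\pi_1).
\]
Multiply by $200\cdot2^{-j}/\omega_0^2$ and sum over $j\ge0$. This gives
\[
\sum_jn_j\le\frac{600}{\omega_0^2}\,e(\pi_0,\pi_1)+\frac1{50}\sum_ia_i .
\]
The processed intervals form a binary tree, so $\sum_ia_i=1+\sum_jn_j$. The result follows.
\end{proof}

\section{The main algorithm}\label{sec:main}

We make the following assumptions on \eqref{eq:vip}.
\begin{itemize}
\item[(A1)] The functions $f,g_1,\dots,g_m:\R^n\to\R$ are convex, and their Hessians are Lipschitz continuous with constants $L_0,L_1,\dots,L_m$. The map $M:\R^n\to\R^n$ is monotone, and $M'$ is $L_M$-Lipschitz continuous.
\item[(A2)] There are $x^*\in C$ and $\lambda^*\ge0$ with $F(x^*)+\sum_i\lambda_i^*\nabla g_i(x^*)=0$ and $\lambda_i^*g_i(x^*)=0$ for all $i$. We are given $x_0\in\R^n$ and positive numbers $D,w_1,\dots,w_m$ such that $\norm{x^*-x_0}\le D$ and $\lambda_i^*\le w_i$.
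\end{itemize}
Define
\begin{equation}\label{eq:L}
L=L_0+\sum_{i=1}^mw_iL_i,\qquad
\Theta=D\norm{F(x_0)}+\sum_{i=1}^mw_i\big(|g_i(x_0)|+D\norm{\nabla g_i(x_0)}\big).
\end{equation}

\begin{definition}
A point $x$ is an \emph{$\varepsilon$-solution} of \eqref{eq:vip} if, for all $z\in C$ with $\norm{z-x_0}\le D$,
\[
\Gap(x,z):=f(x)-f(z)+\inner{M(x)}{x-z}+2\sum_{i=1}^mw_i[g_i(x)]_+\le\varepsilon .
\]
\end{definition}

By convexity, monotonicity and (A2),
\[
f(x)-f(x^*)+\inner{M(x)}{x-x^*}\ge\inner{F(x^*)}{x-x^*}\ge-\sum_i\lambda_i^*g_i(x).
\]
Consequently,
\begin{equation}\label{eq:pos}
\Gap(x,x^*)\ge\sum_iw_i[g_i(x)]_+\ge0 .
\end{equation}
An $\varepsilon$-solution thus satisfies $\sum_iw_i[g_i(x)]_+\le\varepsilon$. It also satisfies $\inner{F(z)}{x-z}\le\varepsilon$ for all $z$ as above, and $|f(x)-f(x^*)|\le\varepsilon$ if $M=0$.

\medskip\noindent{\bf Parameters and scaling.}
Choose a real number $K\ge\max\{8,\sqrt m\}$ and put
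\[
\tau=\frac1K,\qquad \theta=\frac\delta K,\qquad \kappa=\frac K{16},\qquad \rho_i=\frac{32w_i}K .
\]
We change variables to $K^{3/2}(x-x_0)/D$ and multiply $M$ by $D/K^{3/2}$. This leaves $\Gap$, $\Theta$, $LD^3$ and $L_MD^3$ unchanged. So from now on
\[
x_0=0,\qquad D=K^{3/2}.
\]

\noindent{\bf Minorants.}
For $\mu>0$ define
\[
G_0(x,\mu)=\tau f(x),\qquad G_i(x,\mu)=\mu\,\chi\big(\rho_ig_i(x)/\mu\big)\quad(i=1,\dots,m).
\]
The state of the algorithm contains a point $x_k$, a vector $y\in(0,1)^{2m}$ and affine functions $\hat g_i\le g_i$. These determine the affine functions and weights
\begin{equation}\label{eq:T}
\begin{aligned}
T_0(x,\mu)&=\tau\big(f(x_k)+\inner{\nabla f(x_k)}{x-x_k}\big),&\nu_0&=K-1,\\
T_i(x,\mu)&=\rho_iy_i\hat g_i(x)-\mu\psi(y_i),&\nu_i&=1+2\kappa y_{m+i}\quad(i=1,\dots,m).
\end{aligned}
\end{equation}
Note that $T_i\le G_i$ for all $(x,\mu)$, and that $1<\nu_i\le K/4$ for $i\ge1$. The state also contains shifts $\eta_1,\dots,\eta_m$ and aggregates $\ell_0,\dots,\ell_m$. Each $\ell_i$ is a convex combination of past functions $T_i$. We write
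\[
\ell_i(x,\mu)=\ell_i(x,0)-\mu s_i,\qquad s_i\ge0,\quad s_0=0 .
\]
Gradients are always taken with respect to $x$. The residual of the state at the end of iteration $k$ is
\begin{equation}\label{eq:R}
R_k=M(x_k)+\sum_{i=0}^m\nabla(T_i+\nu_i\ell_i)+2\tau\mu_kx_k .
\end{equation}

\begin{algorithm}[A homotopy proximal-Newton algorithm for \eqref{eq:vip}]\label{alg:main}\ \\
{\bf Input:} $K$ as above, a positive number $\mu_0\ge3\Theta/\delta$, and an integer $N\ge0$.\\
Set $y=(\frac12,\dots,\frac12)$ and let $\hat g_i$ be the tangent of $g_i$ at $x_0$. Define $T_i,\nu_i$ by \eqref{eq:T}, and set $\ell_i=T_i$ and $\eta_i=0$. For $k=1,\dots,N$:
\begin{enumerate}
\item Set $\mu=\mu_k=\mu_{k-1}/(1+\theta)$ and $q=-R_{k-1}/(2\mu)$. For $i=1,\dots,m$ define
\begin{align*}
P(x)&=\frac{M(x)+2\tau\nabla f(x)+(K-2)\nabla\ell_0}{2\mu}+\tau x+x-x_{k-1},\\
c_i&=\frac{\rho_ig_i}\mu,\qquad t_i=\frac{\rho_i\hat g_i}\mu,\qquad d_i=0,\\
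c_{m+i}&=t_{m+i}=\frac\kappa\mu\big(\ell_i(\cdot,\mu)-(1-\tau)\eta_i\big),\qquad d_{m+i}=\frac\kappa\mu(\tau\eta_i+\theta\mu s_i).
\end{align*}
Set $b=P(x_{k-1})+\sum_{j=1}^{2m}y_j\nabla t_j$.
\item Run Algorithm~\ref{alg:hom} from $(x_{k-1},y,t)$ with the vector $q$, and let $(x_k,y,t)$ be its output. Set $\hat g_i=\mu t_i/\rho_i$ and update $T_i,\nu_i$ by \eqref{eq:T}.
\item Update, in this order,
\[
\eta_i\leftarrow(1-\tau)\eta_i+\frac{(G_i-\ell_i)(x_k,\mu_k)}{\nu_i}\quad(i\ge1),\qquad
\ell_i\leftarrow\ell_i+\frac{T_i-\ell_i}{\nu_i}\quad(i\ge0).
\]
\end{enumerate}
\end{algorithm}

Some comments on Algorithm~\ref{alg:main} follow.
\begin{itemize}
\item[(i)] At $h=1$, system \eqref{eq:sys} is a proximal subproblem with center $x_{k-1}$. It contains $f$ and the $g_i$ with weights of order $1/K$. This is the source of the exponent $2/7$.
\item[(ii)] Denote the updated quantities by the superscript $+$. Step 3 gives $\nu_i^+\ell_i^+=(\nu_i^+-1)\ell_i+T_i^+$. So the first residual of the output of step 2 equals $R_k/(2\mu_k)+x_k-x_{k-1}$, and
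\begin{equation}\label{eq:hpe}
\Big\|\frac{R_k}{2\mu_k}+x_k-x_{k-1}\Big\|\le\delta .
\end{equation}
\item[(iii)] The data of step 1 satisfy \eqref{eq:data} whenever $\mu\ge32\tau L+L_M$. In terms of the scale-invariant quantities, this condition reads
\begin{equation}\label{eq:mumin}
\mu\ge\mu_{\min}:=32\,LD^3K^{-11/2}+L_MD^3K^{-9/2}.
\end{equation}
\item[(iv)] The parameters $\mu_k$ follow a fixed schedule. The only adaptive element is the halving in Algorithm~\ref{alg:hom}, and rejected trials are included in all our bounds.
\end{itemize}

\subsection{On the solution of subproblems}

Since $\nabla^2\Psi(y)$ is diagonal, $v$ can be eliminated from \eqref{eq:newton}. A trial therefore solves two linear systems of order $n$. Their matrices are
\[
I+\sum_jy_j\nabla^2c_j(\tilde x)\qquad\text{and}\qquad
P'(\hat x)+\sum_j\Big(y_j\nabla^2c_j(\hat x)+\frac{\nabla c_j(\hat x)\nabla c_j(\hat x)^T}{\psi''(y_j)}\Big).
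\]
These have the usual form of interior-point matrices, and both are symmetric positive definite if $M=0$. Each trial evaluates each of $f,g_i$ (with two derivatives) and $M$ (with one derivative) at $O(1)$ points.

\section{Complexity analysis of Algorithm~\ref{alg:main}}

In this section we assume (A1), (A2) and $\mu_N\ge\mu_{\min}$. Proposition~\ref{pr:inv} shows that the algorithm is well defined. Proposition~\ref{pr:lyap} is the Lyapunov inequality, and Proposition~\ref{pr:cert} relates the Lyapunov function to the accuracy. The main results are Theorems~\ref{th:main} and~\ref{th:main02}.

For the state at the end of iteration $k$, let
\[
\gamma_i=(G_i-\ell_i)(x_k,\mu_k),\qquad \zeta_i=(G_i-T_i)(x_k,\mu_k).
\]
With the convention $\eta_0=0$, the numbers $\gamma_i,\zeta_i,\eta_i$ are nonnegative for all $i\ge0$, and $\zeta_0=0$. Define
\[
V_k=\sum_{i=0}^m\Big(\gamma_i+\big(\tfrac12-\tau\nu_i\big)\eta_i\Big),\qquad
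E_k=\frac{\norm{R_k}^2}{4\mu_k^2}+\frac{V_k}{\mu_k},\qquad
Z_k=\sum_{i=1}^m\nu_is_i+\tau\norm{x_k}^2 .
\]
Note that $V_k\ge\sum_i(\gamma_i+\eta_i/4)$.

\begin{proposition}\label{pr:inv}
We have $E_0\le2$. Every call of Algorithm~\ref{alg:hom} receives a $3\delta$-approximate solution at $h=0$. For every $0\le k\le N$, the state at the end of iteration $k$ satisfies $\sum_i\zeta_i\le2\delta^2\mu_k$ and
\begin{equation}\label{eq:inv}
\norm{\bar c-\nabla\Psi(y)}_y^*\le\delta+\delta^2,\qquad
\sum_{i=1}^my_i\rho_i(g_i-\hat g_i)(x_k)\le\delta^2\mu_k,
\end{equation}
where $\bar c_i=\rho_ig_i(x_k)/\mu_k$ and $\bar c_{m+i}=\kappa(\ell_i(x_k,\mu_k)-\eta_i)/\mu_k$.
\end{proposition}

\begin{proof}
For $k=0$ we have $\nabla\Psi(y)=0$, $\rho_i\le4w_i$ and $\bar c_{m+i}=w_ig_i(x_0)/\mu_0$. So Lemma~\ref{lm:aux}(d) gives $\norm{\bar c}_y^*\le\frac52\Theta/\mu_0\le\delta$, and \eqref{eq:inv} holds. By Lemma~\ref{lm:aux}(c), $V_0=\sum_i\zeta_i\le\delta^2\mu_0$. Also $\norm{R_0}\le5\Theta/D\le2\mu_0$. Hence $E_0\le2$.

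Suppose that \eqref{eq:inv} holds for $k-1$, and consider the input of step 2 at iteration $k$. Its first residual is zero by the choice of $b$. We have $\Phi_\pi(x_{k-1})\le(1+\theta)\delta^2$. The choice of $d$ gives $c(x_{k-1})-d=(1+\theta)\bar c$, so the second residual is at most
\[
(1+\theta)(\delta+\delta^2)+\theta\sqrt{2m}\le3\delta .
\]
Thus Theorem~\ref{th:hom} applies, and the output is a $\delta$-approximate solution at $h=1$. This gives the second inequality in \eqref{eq:inv}. For $i\ge1$,
\[
\frac{\zeta_i}{\mu_k}=\big[\chi(c_i(x_k))+\psi(y_i)-y_ic_i(x_k)\big]+y_i(c_i-t_i)(x_k).
\]
So Lemma~\ref{lm:aux}(c) yields $\sum_i\zeta_i\le2\delta^2\mu_k$. After step 3, $\bar c_i=c_i(x_k)$ and $\bar c_{m+i}=c_{m+i}(x_k)-\kappa\zeta_i/(\nu_i\mu_k)$. Since $\kappa y_{m+i}/\nu_i\le1/2$, Lemma~\ref{lm:aux}(d) gives $\norm{\bar c-c(x_k)}_y^*\le\delta^2$. This proves the first inequality in \eqref{eq:inv}.
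\end{proof}

\begin{proposition}\label{pr:lyap}
Let $e_k$ be the dissipation \eqref{eq:e} between the input and the output of step 2 at iteration $k$. Then
\[
(1+\tau/2)E_k+e_k\le(1+\theta)^2E_{k-1}+1+\theta(Z_k-Z_{k-1}).
\]
\end{proposition}

\begin{proof}
Write $\mu=\mu_k$, $p=x_k-x_{k-1}$, $X=(x_{k-1},\mu_{k-1})$ and $X^+=(x_k,\mu_k)$. Plain symbols refer to the end of iteration $k-1$, the superscript $+$ refers to the end of iteration $k$, and $\Delta$ is their difference. Put
\[
A_i=\Delta\nu_i\,\big(\inner{\nabla\ell_i}{p}+\theta\mu s_i+\tau\eta_i\big).
\]
In particular $A_0=0$.

\emph{The aggregates.} Fix $i\ge0$ and drop it from the notation. Let $\bar\gamma=(G-\ell)(X^+)\ge0$ and $\beta=1/\nu^+$. Since $\mu_{k-1}-\mu=\theta\mu$, we have $\ell(X^+)-\ell(X)=\inner{\nabla\ell}{p}+\theta\mu s$, and similarly for $\ell^+$. Using $\Delta(\nu\ell)=\Delta\nu\,\ell+T^+-\ell$ and $T^+\le G$, we get
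\begin{equation}\label{eq:agg1}
\begin{aligned}
\inner{\Delta\nabla(\nu\ell)}{p}+\theta\mu\,\Delta(\nu s)
&=A-\tau\eta\,\Delta\nu+(T^+-\ell)(X^+)-(T^+-\ell)(X)\\
&\ge A-\tau\eta\,\Delta\nu+\bar\gamma-\zeta^+-\gamma .
\end{aligned}
\end{equation}
Step 3 gives $\gamma^+=(1-\beta)\bar\gamma+\beta\zeta^+$. For $i\ge1$ it also gives $\eta^+=(1-\tau)\eta+\beta\bar\gamma$, and we have $\beta\ge4\tau$. Therefore
\begin{equation}\label{eq:agg2}
\begin{aligned}
\gamma^++\big(\tfrac12-\tau\nu^+\big)\eta^+
&\le(1-\tau)\Big[\bar\gamma+\big(\tfrac12-\tau\nu^+\big)\eta\Big]+\zeta^+\\
&=(1-\tau)\Big[\gamma+\big(\tfrac12-\tau\nu\big)\eta+\bar\gamma-\gamma-\tau\eta\,\Delta\nu\Big]+\zeta^+ .
\end{aligned}
\end{equation}
This holds for $i=0$ as well, because then $\eta=\eta^+=0$ and $\beta\ge\tau$. Combine \eqref{eq:agg1} and \eqref{eq:agg2}, sum over $i$, and use $\sum_i\zeta_i^+\le2\delta^2\mu$. We obtain
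\begin{equation}\label{eq:agg3}
\frac1\mu\sum_i\inner{\Delta\nabla(\nu_i\ell_i)}{p}\ge\frac{V_k}{(1-\tau)\mu}-\frac{V_{k-1}}\mu+\frac1\mu\sum_iA_i-\theta\sum_i\Delta(\nu_is_i)-6\delta^2 .
\end{equation}

\emph{The dissipation.} For $\mathcal J=\{m+1,\dots,2m\}$ we have $e_{\mathcal J}=\sum_iA_i/(2\mu)$. By Lemma~\ref{lm:diss}, this is at least $-54\delta^2$. Substituting the data of step 1 in \eqref{eq:e} gives
\[
e_k=\frac{\inner{\Delta M}{p}}{2\mu}+\frac1\mu\sum_{i=0}^m\inner{\Delta\nabla T_i}{p}+\frac1{2\mu}\sum_iA_i+\tau\norm p^2+\norm{p-q}^2+54\delta^2 .
\]
The last term of \eqref{eq:R} contributes to $\inner{\Delta R}{p}/\mu$ the amount
\[
2\tau\inner{x_k-(1+\theta)x_{k-1}}{p}\ge2\tau\norm p^2-\theta\tau\big(\norm{x_k}^2-\norm{x_{k-1}}^2\big).
\]
Together with \eqref{eq:agg3} and $\inner{\Delta M}{p}\ge0$, these relations yield
\begin{equation}\label{eq:dis}
\frac{\inner{\Delta R}{p}}\mu+\norm{p-q}^2\ge e_k+\tau\norm p^2+\frac{V_k}{(1-\tau)\mu}-\frac{V_{k-1}}\mu-\theta(Z_k-Z_{k-1})-114\delta^2 .
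\end{equation}

\emph{The residual.} Let $\hat R=R_k/(2\mu)$ and $r=\hat R+p$, so that $\norm r\le\delta$ by \eqref{eq:hpe}. Since $\Delta R/\mu=2(\hat R+q)$, we have the identity
\[
\norm{\hat R}^2+\frac{\inner{\Delta R}{p}}\mu+\norm{p-q}^2=\norm q^2+\norm r^2 .
\]
Insert \eqref{eq:dis} and use $\tau\norm p^2\ge\frac\tau2\norm{\hat R}^2-\delta^2$. The claim follows because $\norm q^2+V_{k-1}/\mu\le(1+\theta)^2E_{k-1}$ and $116\delta^2\le1$.
\end{proof}

\begin{proposition}\label{pr:cert}
Let $\Lambda_k=\log(\mu_0/\mu_k)$. For $0\le k\le N$ and every $z\in C$ with $\norm z\le D$,
\[
\frac{\Gap(x_k,z)}{\mu_k}+\frac{Z_k}2\le KE_k+K^2(12+2\Lambda_k).
\]
\end{proposition}

\begin{proof}
Write $x=x_k$, $\mu=\mu_k$ and $\varrho=\norm x/D$, so that $\tau\norm x^2=K^2\varrho^2$. Consider the affine function $\mathcal A=\sum_{i=0}^m(T_i+\nu_i\ell_i)(\cdot,\mu)$. By \eqref{eq:R},
\begin{equation}\label{eq:c1}
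\begin{aligned}
\mathcal A(x)-\mathcal A(z)+\inner{M(x)}{x-z}&=\inner{R_k-2\tau\mu x}{x-z}\\
&\le\frac{K\norm{R_k}^2}{4\mu}+\tau\mu\big(\norm z^2-\norm x^2\big)\\
&\le\frac{K\norm{R_k}^2}{4\mu}+\mu K^2(1-\varrho^2).
\end{aligned}
\end{equation}
Since $z\in C$, we have $T_i(z,\mu)\le0$ and $\ell_i(z,0)\le0$ for $i\ge1$. Hence
\begin{equation}\label{eq:c2}
\mathcal A(z)\le f(z)-\mu\sum_i\nu_is_i .
\end{equation}

Next we bound $\mathcal A(x)$ from below, with all functions evaluated at $(x,\mu)$. The term $i=0$ equals $f(x)-(K-1)\gamma_0$. For $i\ge1$,
\[
T_i+\nu_i\ell_i=2G_i-\zeta_i-\gamma_i+2\kappa y_{m+i}\ell_i .
\]
By convexity, $-\rho_ig_i(x)\le4\Theta(1+\varrho)\le\mu_0(1+\varrho)$. So Lemma~\ref{lm:aux}(e) gives
\[
G_i\ge-\mu(2+\Lambda_k+\varrho),\qquad G_i\ge\rho_ig_i(x)/2 .
\]
From \eqref{eq:inv}, Lemma~\ref{lm:aux}(f) and $\kappa\rho_i=2w_i$, we get
\[
2\kappa y_{m+i}\ell_i\ge2\mu y_{m+i}\bar c_{m+i}\ge2\kappa[G_i-\gamma_i-\eta_i]_+-4\mu\ge2w_i[g_i(x)]_+-2\kappa(\gamma_i+\eta_i)-4\mu .
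\]
Summing, and using $m\le K^2$ and $\sum_i\zeta_i\le\mu$, we find
\begin{equation}\label{eq:c3}
\mathcal A(x)\ge f(x)+2\sum_iw_i[g_i(x)]_+-KV_k-\mu K^2(9+2\Lambda_k+2\varrho).
\end{equation}
Now combine \eqref{eq:c1}--\eqref{eq:c3} and use $2\varrho\le2+\varrho^2/2$.
\end{proof}

\begin{theorem}[{\bf Complexity for given parameters}]\label{th:main}
Assume \emph{(A1)}, \emph{(A2)} and $\mu_N\ge\mu_{\min}$. Then Algorithm~\ref{alg:main} performs $O(K+N)$ trials in total, and $x_N$ is an $\varepsilon$-solution with
\[
\varepsilon=16K(K+N)\,\mu_0\,(1+\delta/K)^{-N}.
\]
\end{theorem}

\begin{proof}
We have $(1+\theta)^2\le1+\tau/2$, $E_0\le2$ and $Z_0\ge0$. So summing Proposition~\ref{pr:lyap} over $k$ gives
\[
E_N+\sum_{k=1}^Ne_k\le3+N+\theta Z_N .
\]
Apply Proposition~\ref{pr:cert} with $z=x^*$, and use \eqref{eq:pos} and $K\Lambda_N\le\delta N$. This yields
\[
\theta Z_N\le2\delta E_N+24\delta K+4\delta^2N .
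\]
Therefore $E_N/2+\sum_ke_k\le2(K+N)$. Both $E_N$ and the $e_k$ are nonnegative. The bound on the number of trials now follows from Theorem~\ref{th:hom}. The bound on the accuracy follows from Proposition~\ref{pr:cert} and $E_N\le4(K+N)$.
\end{proof}

\begin{theorem}[{\bf Complexity for a given tolerance}]\label{th:main02}
There is an absolute constant $C_0\ge1$ with the following property. Assume \emph{(A1)} and \emph{(A2)}, let $\varepsilon>0$, and put
\begin{equation}\label{eq:Lambda}
\Lambda=\log\Big(3+m+\frac{\Theta+(L+L_M)D^3}{\varepsilon}\Big),\qquad \varepsilon'=\frac\varepsilon{C_0\Lambda}.
\end{equation}
Run Algorithm~\ref{alg:main} with
\[
K=\max\Big\{8,\ \sqrt m,\ \Big(\frac{128LD^3}{\varepsilon'}\Big)^{2/7},\ \Big(\frac{4L_MD^3}{\varepsilon'}\Big)^{2/5}\Big\},\qquad
\mu_0=\max\Big\{\frac{3\Theta}\delta,\ \frac{\varepsilon'}{K^2}\Big\},
\]
and let $N$ be the first index with $\mu_N\le\varepsilon'/K^2$. Then $x_N$ is an $\varepsilon$-solution of \eqref{eq:vip}, and the number of linear systems solved is bounded by \eqref{eq:bound}.
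\end{theorem}

\begin{proof}
By \eqref{eq:mumin} and the choice of $K$, we have $\mu_{\min}\le\varepsilon'/(2K^2)\le\mu_N$. So Theorem~\ref{th:main} applies. Moreover,
\[
N\le1+\frac{2K}\delta\log\frac{\mu_0K^2}{\varepsilon'}=O\big(K(\Lambda+\log C_0)\big).
\]
The accuracy of $x_N$ is thus at most $16\varepsilon'(1+N/K)=O\big((1+\log C_0)/C_0\big)\,\varepsilon$. This is at most $\varepsilon$ once $C_0$ is large enough. With $C_0$ fixed, there are $O(K\Lambda)$ trials, and each solves two linear systems.
\end{proof}

\begin{corollary}\label{cor:cp}
Let $M=0$ and assume \emph{(A1)} and \emph{(A2)}. A point $x$ with
\[
|f(x)-f(x^*)|\le\varepsilon\qquad\text{and}\qquad\sum_iw_i[g_i(x)]_+\le\varepsilon
\]
can be found by solving $\widetilde O\big(1+\sqrt m+(LD^3/\varepsilon)^{2/7}\big)$ symmetric positive definite linear systems of order $n$.
\end{corollary}

\begin{proof}
Combine Theorem~\ref{th:main02} with \eqref{eq:pos} and the comment following it.
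\end{proof}

\begin{remark}[Optimality of the exponents]
Let $m=0$, so that each trial makes $O(1)$ oracle calls. If $M=0$, every deterministic second-order method needs $\Omega((L_0D^3/\varepsilon)^{2/7})$ calls in high dimension \cite{ASS}.

Now let $f=0$, and suppose that $M$ has a zero $x^*$ within distance $D/2$ of $x_0$. Testing an $\varepsilon$-solution $x$ at $z=x^*-\frac D2M(x)/\norm{M(x)}$ shows that $\norm{M(x)}\le2\varepsilon/D$. By \cite{JY}, every deterministic second-order method needs $\Omega((L_MD^3/\varepsilon)^{2/5})$ calls to guarantee this in high dimension. Hence neither exponent of $\varepsilon$ in \eqref{eq:bound} can be lowered.
\end{remark}

\section{Examples and limitations}

\noindent{\bf Exactly feasible solutions.}
Let $M=0$. Suppose we know a point $\bar x$ with $g_i(\bar x)<0$ for all $i$, and a number $\Omega\ge\max\{\varepsilon,f(\bar x)-f(x^*)\}$. Since $x^*$ minimizes the Lagrangian, $\sum_i\lambda_i^*|g_i(\bar x)|\le\Omega$. So we may take $w_i=\Omega/|g_i(\bar x)|$. If $x$ is an $\varepsilon$-solution, then $(1-\varepsilon/\Omega)x+(\varepsilon/\Omega)\bar x$ is feasible, and its objective value is at most $f(x^*)+2\varepsilon$.

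\medskip\noindent{\bf Bilinear coupling.}
Consider $\min_\xi\max_\upsilon\,f_1(\xi)+\inner{A\xi-b}{\upsilon}-f_2(\upsilon)$, where $f_1,f_2$ are convex with Lipschitz Hessians, and each player has smooth convex constraints. This is \eqref{eq:vip} with $f=f_1+f_2$ and an affine monotone $M$. Hence $\widetilde O(1+\sqrt m+(LD^3/\varepsilon)^{2/7})$ linear systems suffice, and the bound depends on $A$ only through $D$, the $w_i$ and the logarithm. The cubic min-max problem used for the experiments in \cite{APS} has this form.

\medskip\noindent{\bf Limitations.}
The algorithm needs $D$, the $w_i$ and the Lipschitz constants. Our absolute constants are very large, and we report no numerical experiments. We have not removed the logarithmic factors from the last two terms of \eqref{eq:bound}, and we make no optimality claim for the first.

Finally, $L$ is defined through a separate bound for each multiplier. If only a bound $w$ on $\sum_i\lambda_i^*$ is known, we must take $w_i=w$ for all $i$. Then $L$ may be $m$ times larger than $L_0+w\max_iL_i$, which costs a factor $m^{2/7}$ in the second term of \eqref{eq:bound}. We do not know whether this factor can be avoided.

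\appendix
\section{An auxiliary result}

\begin{lemma}\label{lm:aux}
Let $y,y'\in(0,1)^J$ and $v,c\in\R^J$.
\begin{itemize}
\item[\emph{(a)}] If $\omega=\norm v_y<1$, then $y+v\in(0,1)^J$, the norms $\norm\cdot_y^*$ and $\norm\cdot_{y+v}^*$ differ by a factor of at most $1/(1-\omega)$, and
\[
\norm{\nabla\Psi(y+v)-\nabla\Psi(y)-\nabla^2\Psi(y)v}_y^*\le\omega^2/(1-\omega).
\]
\item[\emph{(b)}] With $B=\inner{\nabla\Psi(y')-\nabla\Psi(y)}{y'-y}$, we have $\norm{y'-y}_y\le B+\sqrt B$.
\item[\emph{(c)}] If $\norm{c-\nabla\Psi(y)}_y^*\le s\le1/2$, then $\sum_j\big(\chi(c_j)+\psi(y_j)-c_jy_j\big)\le s^2$.
\item[\emph{(d)}] $|v_j|\le y_j\norm v_y$, \ $\norm c_y^*\le\sum_jy_j|c_j|$ \ and \ $\norm{\nabla\Psi(y)}_y^*\le\sqrt J$.
\item[\emph{(e)}] For $a\in\R$, \ $\chi(a)\ge a/2$ \ and \ $\chi(a)\ge-1-\log(1+[-a]_+)$.
\item[\emph{(f)}] If $\norm{c-\nabla\Psi(y)}_y^*\le1$, then $y_jc_j\ge[c_j]_+-2$ for all $j$.
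\end{itemize}
\end{lemma}

\begin{proof}
The function $\Psi$ is standard self-concordant, so (a)--(c) follow from \cite[Section 5.1]{Nes18}. For (b), use the inequality $B\ge\omega^2/(1+\omega)$ with $\omega=\norm{y'-y}_y$. For (c), note that the sum is the optimality gap at $y$ of $\Psi-\inner c\cdot$. Its Newton decrement is at most $s$, so the gap is at most $-s-\log(1-s)\le s^2$.

Item (d) follows from $\psi'(y)=(1-y)^{-1}-y^{-1}$ and $\psi''(y)=(1-y)^{-2}+y^{-2}$. For (e), insert $y=1/2$ and $y=1/(2+2[-a]_+)$ in the definition of $\chi$. In (f), we have $|c_j-\psi'(y_j)|\le y_j^{-1}+(1-y_j)^{-1}$. Hence $y_jc_j\ge-2$ and $(1-y_j)c_j\le2$.
\end{proof}

\end{document}
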